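\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pP}{\mathbb{P}}
\newcommand{\pE}{\mathbb{E}}
\newcommand{\Prw}{\operatorname{P}}
\newcommand{\Erw}{\operatorname{E}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\mix}{\operatorname{mix}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\title{An integral test for the invariance principle of random walks in
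weakly disordered, correlated environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nearest neighbor random walks on $\Z^d$, $d\geq3$, whose transition
probabilities are a small stationary perturbation of those of simple random
walk. The environment is a function of i.i.d.\ variables, and a variable at
distance $r$ has influence at most of order $g(r)r^{-1-d/2}$, with $g$
non-increasing. This allows non-summable correlations of order
$g(r)^2r^{-2}$. We prove a quenched invariance principle whenever
$\int^\infty g(r)^2\,dr/r<\infty$, without assuming any symmetry or any
balanced direction. The condition is optimal: for every $g$ with divergent
integral, there are arbitrarily weak perturbations, reflection invariant and
balanced in one direction, in which the walk is not diffusive. This extends
the theorems of Baur~\cite{Ba} and of Bricmont and Kupiainen~\cite{BK} for
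independent environments up to the exact threshold of dependence.
\end{abstract}

\section{Introduction and main results}
\subsection{The model}
Throughout, $d\geq 3$. An environment $\omega$ attaches to each $x\in\Z^d$ a
probability vector $\omega_x$ on the unit vectors $\pm e_1,\dots,\pm e_d$.
The random walk in this environment is the Markov chain $(X_n)_{n\geq0}$ that
jumps from $x$ to $x+e$ with probability $\omega_x(e)$. For $X_0=x$, its
(quenched) law and expectation are $\Prw_{x,\omega}$ and $\Erw_{x,\omega}$.

Our environments are stationary but need not be independent. Let
$\xi=(\xi_y)_{y\in\Z^d}$ be i.i.d.\ under $\pP$, with values in a standard
Borel space, and let
$$\omega_x=\omega_x(\xi)=\Phi\big((\xi_{x+y})_{y\in\Z^d}\big)$$
for a measurable map $\Phi$. Averaging $\Prw_{0,\omega}$ over $\pP$ gives the
annealed law. We write $\xi^y$ for the configuration in which $\xi_y$ is
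replaced by an independent copy $\xi_y'$, and $\br y=1+|y|$. Our two
assumptions are the following.
\begin{itemize}
\item Condition $\mathbf{A0}(\e)$: $|\omega_x(e)-1/(2d)|\leq\e$ for all $x$
and $e$.
\item Condition $\mathbf D(g)$, for a non-increasing
$g:[1,\infty)\to(0,\infty)$: there is a measurable function $\w\geq1$ with
$\pE\exp(\w(\xi_0)^2/4)\leq2$ such that for every $y$, almost surely,
$$
\|\omega_0(\xi)-\omega_0(\xi^y)\|_1\leq\kappa(y)\big(\w(\xi_y)+\w(\xi'_y)\big),
\qquad \kappa(y)=\frac{g(\br y)}{\br y^{1+d/2}}.
$$
\end{itemize}
The weight $\w$ is there to admit Gaussian variables, and one may think of
$\w\equiv1$. Baur~\cite{Ba} works with i.i.d.\ environments and imposes two
further conditions, which our positive result does not need.
\begin{itemize}
\item Condition $\mathbf{A1}$: for each reflection $O$ in a coordinate
hyperplane, $(\omega_{Ox}(Oe))_{x,e}$ has the same law as $\omega$.
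\item Condition $\mathbf B$: $\omega_x(e_1)=\omega_x(-e_1)$ for all $x$.
\end{itemize}

\subsection{Main results}
Let $X^n_t$, $t\geq0$, be the linear interpolation of the walk, evaluated at
time $tn$. Everything depends on whether
\begin{equation}\label{test}
\int_1^\infty g(r)^2\,\frac{dr}{r}<\infty .
\end{equation}

\begin{theorem}[Quenched invariance principle]\label{thm-clt}
Let $g$ satisfy \eqref{test}. There is $\e_0=\e_0(d,g)>0$ such that under
$\mathbf D(g)$ and $\mathbf{A0}(\e_0)$ the following holds. There are a
deterministic $v\in\R^d$ and a deterministic positive definite matrix $\Sigma$
such that for $\pP$-almost every $\omega$, under $\Prw_{0,\omega}$,
$$\big((X^n_t-tnv)/\sqrt n\big)_{t\geq0}$$
converges in law, locally uniformly, to a Brownian motion with covariance
matrix $\Sigma$. If $\mathbf{A1}$ holds as well, then $v=0$ and $\Sigma$ is
diagonal.
\end{theorem}

\begin{corollary}[Mean sojourn times]\label{cor-times}
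Let $\tau_L=\inf\{n:|X_n-X_0|>L\}$. If $v=0$ in Theorem~\ref{thm-clt}, then
$\Erw_{0,\omega}[\tau_L]/L^2\to1/\operatorname{tr}\Sigma$ for $\pP$-almost
every $\omega$.
\end{corollary}

The integral condition cannot be weakened, even if $\mathbf{A1}$ and
$\mathbf B$ are added.

\begin{theorem}[Optimality]\label{thm-sharp}
Let $g$ be positive and non-increasing, and suppose that \eqref{test} fails.
For every $\e>0$ there is an environment satisfying $\mathbf D(g)$,
$\mathbf{A0}(\e)$, $\mathbf{A1}$ and $\mathbf B$ for which $X_n/\sqrt n$ is
not tight under the annealed law. In particular, the conclusion of
Theorem~\ref{thm-clt} fails for all $v$ and $\Sigma$.
\end{theorem}

Every i.i.d.\ environment satisfies $\mathbf D(g)$ with $g(r)=1/r$. For an
example with long-range dependence, let the $\xi_y$ be standard Gaussians or
fair signs, let $\Psi$ be bounded and Lipschitz with $\sum_e\Psi_e=0$, and put
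$$
\omega_x(e)=\frac1{2d}+\e\,\Psi_e\Big(\sum_yh(y)\xi_{x+y}\Big),\qquad
|h(y)|\leq\frac{C}{\br y^{1+d/2}\log^b(1+\br y)} .
$$
The underlying field can have covariances of order $|x|^{-2}\log^{-2b}|x|$.
Theorem~\ref{thm-clt} applies for $b>1/2$, and so also for every faster power
decay of $h$. This includes the Gaussian free field in $d\geq5$, for which
$|h(y)|\leq C\br y^{1-d}$.

The perturbative theory began with Bricmont and Kupiainen~\cite{BK}, who proved
diffusivity for isotropic i.i.d.\ environments. Sznitman and
Zeitouni~\cite{SZ} treated isotropic diffusions with finite range of
dependence. Exit laws were analyzed by Bolthausen and Zeitouni~\cite{BZ} and,
under $\mathbf{A1}$, by Baur and Bolthausen~\cite{BB}. Our starting point is
the invariance principle of Baur~\cite{Ba} for i.i.d.\ environments under
$\mathbf{A0}$, $\mathbf{A1}$ and $\mathbf B$. Theorem~\ref{thm-clt} contains
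it, as well as the version without $\mathbf B$ that is expected there. We do
not use the results of these papers.

On the basis of a non-rigorous renormalization argument, Bouchaud, Comtet,
Georges and Le Doussal~\cite{BCGL} predicted that weak disorder in $d>2$ is
irrelevant when the correlations of the drift decay with an exponent larger
than two. The rigorous results near this threshold that we know of concern
drifts with an explicit invariant measure. For doubly stochastic environments,
the central limit theorem holds under the $H_{-1}$ condition, see Kozma and
T\'oth~\cite{KT} and T\'oth~\cite{To}. For anomalous behavior at and beyond
the threshold, see T\'oth and Valk\'o~\cite{TV} and Armstrong, Bou-Rabee and
Kuusi~\cite{ABK1,ABK2}. Condition \eqref{test} says that
$g(|x|)^2|x|^{-2}$ is summable against the Green's function $|x|^{2-d}$. It is
thus an $H_{-1}$ condition, and Theorem~\ref{thm-clt} shows that at weak
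disorder it suffices for drifts with no special structure.

We do not remove the smallness assumption $\mathbf{A0}$, and in the absence of
symmetry we do not decide when $v$ vanishes.

\subsubsection{Plan of the paper and ideas of the proofs}
As in~\cite{BK,SZ,BZ,Ba}, we propagate a condition from small to large scales.
After some preliminaries in Section~\ref{Sprel}, it is stated in
Section~\ref{Scond}. Section~\ref{Strap} shows that traps can be left along a
randomly chosen ray. This takes the place of Condition $\mathbf B$.

Section~\ref{Sreg} is deterministic. We derive regularity from closeness to a
Gaussian on all scales, in the spirit of Avellaneda and Lin~\cite{AL}, and
then bound the sensitivity of the walk to each $\xi_y$, in the spirit of
Gloria and Otto~\cite{GO}. The disorder left at time $n$ has size $g(n)$,
which may decay only logarithmically. We can therefore afford no logarithmic
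loss in the leading terms.

Section~\ref{Sind} contains the induction step. A concentration inequality
shows that, apart from a very rare event, a failure at time $n$ is caused by
local defects on much smaller scales. We remove these by the resampling
procedure of Moser and Tardos~\cite{MT}, and use the trap estimate to see that
the walk hardly notices. We then show that doubling the time changes the
annealed diffusion matrix only by $O(g(n)^2)$, which is summable by
\eqref{test}. Theorem~\ref{thm-clt} follows in Section~\ref{Sclt}.
Section~\ref{Ssharp} proves Theorem~\ref{thm-sharp} by a variant of the
resolvent method of~\cite{TV}.

\subsection{Notation}
We write $P$ for the quenched transition operator and $p_t(x,y)$ for the
kernel of $P^t$, and we often drop $\omega$. Primes on $P$, $p$ and $\Erw$
refer to a second environment $\omega'$. The annealed law
$\bar p_t=\pE p_t(0,\cdot)$ has mean $m_t$ and covariance matrix $t\Lambda_t$.
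We put $\w_y=\w(\xi_y)$ and $|\nabla f|(z)=\max_{e,e'}|f(z+e)-f(z+e')|$, so
that
$$|(P'-P)f(z)|\leq\|\omega'_z-\omega_z\|_1|\nabla f|(z).$$
We write $x\equiv x'$ if $\|x-x'\|_1$ is even.

Let $a=1/100$. The other parameters are fixed in the order
$\delta,\eta,\zeta,\theta,K,n_0,\e_0$, where $\delta,\eta,\zeta,\theta$ are
small and $K\geq1000d$. Constants $C,c$ depend only on $d$, $g$ and the
parameters already fixed. The meaning of ``large'' and of $o(1)$ may depend on
$d,g$ and all parameters up to $K$, but not on $\e$ or on the environment.

\section{Preliminaries}\label{Sprel}
\subsection{The influence profile and finite range approximations}
Up to the end of Section~\ref{Sclt} we assume \eqref{test}. We replace $g(r)$
by the larger function $(g(1)+\int_1^rg(u)\,du/u)/\log(er)$. It is
non-increasing and satisfies \eqref{test} by Hardy's inequality. Now
$g(r)\log(er)$ is non-decreasing. Together with \eqref{test} and monotonicity,
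this gives
\begin{equation}\label{greg}
g(r)\geq\frac c{\log(er)},\qquad g(r^\theta)\leq\frac{g(r)}\theta\quad(0<\theta\leq1),
\qquad \lim_{r\to\infty}g(r)^2\log r=0 .
\end{equation}
Also $g(u)\leq(1+\log(r/u))g(r)$ for $u\leq r$. Hence
$\kappa(y)\leq C\kappa(y')$ if $\br{y'}\leq4\br y$, and for $R\geq1$
$$\sum_{|y|\leq R}\kappa(y)\leq Cg(R)R^{d/2-1},\qquad
\sum_{|y|>R}\kappa(y)^2\leq Cg(R)^2R^{-2}.$$
Treating separately the $y$ within distance $|x|/2$ of $0$ or $x$, we get
\begin{equation}\label{conv}
\kappa*\kappa(x)\leq Cg(\br x)^2\br x^{-2}.
\end{equation}

Fix $\e\leq1/(4d)$, and call a random environment \emph{admissible} if it
satisfies $\mathbf D(g)$ and $\mathbf{A0}(\e)$. If $\omega$ is admissible,
then so is
$$\omega^R_x=\pE\big[\omega_x\,\big|\,\xi_y,\ |y-x|\leq R\big].$$
Reveal the remaining variables one at a time. The martingale increment due to
$\xi_y$ is bounded by $C\kappa(y-x)\w_y$, so it is conditionally sub-Gaussian.
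Consequently, for $1\leq R\leq R'\leq\infty$,
\begin{equation}\label{azuma}
\pP\big(\|\omega_x^{R'}-\omega_x^R\|_1>\lambda g(R)/R\big)\leq Ce^{-c\lambda^2}.
\end{equation}

\subsection{Two inequalities on product spaces}
The first is Finner's inequality~\cite{Fi}. Suppose that $F_\alpha\geq1$
depends only on the variables in a finite set $I_\alpha$, and that the
exponents $q_\alpha\geq0$ satisfy $\sum_{\alpha:\,y\in I_\alpha}q_\alpha\leq1$
for every $y$. Then
\begin{equation}\label{finner}
\pE\prod_\alpha F_\alpha^{q_\alpha}\leq\prod_\alpha(\pE F_\alpha)^{q_\alpha}.
\end{equation}
The second is a concentration inequality that records where an exceptional
event takes place. It rests on an identity of the kind used by Ivanisvili, van
Handel and Volberg~\cite{IHV}.

\begin{lemma}\label{conc}
Let $\xi$ be indexed by a finite set $\T$. There is a positive linear operator
$\cH$ such that $\pE\cH h=4|\T|\pE h$, such that $\cH h$ depends only on the
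variables on which $h$ depends, and with the following property. Let $F$ be
bounded and $B$ an event. Suppose that
$$|F(\xi)-F(\xi^y)|\leq\w(\xi'_y)b_y(\xi)\quad\text{whenever }\xi,\xi^y\notin B,$$
where $\sum_yb_y^2\leq\sigma^2$ and $0\leq b_y\leq\sigma'$. Then
$$|F-\pE F|\leq Z+2\|F\|_\infty\cH1_B,\qquad
\|Z\|_{L^q}\leq C\big(\sqrt q\,\sigma+q^2\sqrt{\sigma\sigma'}\big)\quad(q\geq4).$$
\end{lemma}
\begin{proof}
Let $\pE_y$ integrate out $\xi_y$. Take independent Bernoulli($p$) variables
$\beta_y$, and obtain $\xi^{(p)}$ from $\xi$ by resampling the coordinates
with $\beta_y=0$. Then $\xi^{(p)}$ has law $\pP$ and is independent of
$\beta$. Given $\xi$ and $\beta_y=0$, the variable $(F-\pE_yF)(\xi^{(p)})$ has
mean zero. Differentiating $\pE[F(\xi^{(p)})\mid\xi]$ in $p$ therefore gives
$$
F-\pE F=\int_0^1\pE\Big[\sum_y(\beta_y-p)(F-\pE_yF)(\xi^{(p)})\,\Big|\,\xi\Big]
\frac{dp}{p(1-p)} .
$$
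Write $F-\pE_yF=f_y+f'_y$, where $f_y(\xi)$ is the average over $\xi_y'$ of
$(F(\xi)-F(\xi^y))1_{\{\xi,\xi^y\notin B\}}$. Then $|f_y|\leq Cb_y$ and
$|f_y'|\leq2\|F\|_\infty(1_B+\pE_y1_B)$. The $f'_y$ contribute at most
$2\|F\|_\infty\cH1_B$, where
$$
\cH h=\int_0^1\pE\Big[\sum_y|\beta_y-p|\,(h+\pE_yh)(\xi^{(p)})\,\Big|\,\xi\Big]
\frac{dp}{p(1-p)} .
$$
This operator has the stated properties, as $\pE|\beta_y-p|=2p(1-p)$. Let $Z$
be the modulus of the contribution of the $f_y$. Rosenthal's inequality with
its sharp constants~\cite{Pi} bounds the $L^q$ norm of a sum of independent
centered $U_y$ by
$C\sqrt q(\sum\pE U_y^2)^{1/2}+Cq(\sum\pE|U_y|^q)^{1/q}$. Applied given
$\xi^{(p)}$, it yields
$$\Big\|\sum_y(\beta_y-p)f_y(\xi^{(p)})\Big\|_{L^q}\leq
C\sqrt{qp(1-p)}\,\sigma+Cq\,(p(1-p))^{1/q}\sqrt{\sigma\sigma'}.$$
It remains to integrate over $p$.
\end{proof}

\section{Condition C and the main technical statement}\label{Scond}
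\subsection{The condition}
For $t\geq1$ and $x\in\Z^d$, let $\cT_{t,x}$ consist of the functions
$\pm Y_i$ and $\pm Y_iY_j$, $1\leq i,j\leq d$, where $Y(y)=(y-x-m_t)/\sqrt t$.
Put
\begin{align*}
\dev_t(x)&=\max\big\{P^tf(x)-\pE P^tf(x): f\in\cT_{t,x}\big\},\\
\mix_t(x)&=\max\big\{\|p_t(x,\cdot)-p_t(x',\cdot)\|_1:x'\equiv x,\ |x'-x|\leq\delta\sqrt t\big\},\\
\err_t(x)&=\max\big\{\dev_t(x)/\eta,\ \mix_t(x)/\sqrt\delta\big\}.
\end{align*}
Condition $\mathbf C(n)$ requires that for \emph{every} admissible environment
and all $1\leq t\leq n$,
$$\pP(\err_t(0)>1)\leq t^{-K}\qquad\text{and}\qquad\|\Lambda_t-I/d\|\leq1/(2d).$$

\begin{proposition}\label{main}
There are $\delta,\eta,K,n_0,C$ and a sequence $\alpha_n\to0$, depending only
on $d$ and $g$, such that for $n>n_0$, Condition $\mathbf C(n-1)$ implies the
following for every admissible environment.
\begin{enumerate}
\item[(i)] With probability at least $1-n^{-2}$, $\dev_t(x)\leq\alpha_n$ for
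all $|x|\leq2n$ and $n^{1/5}\leq t\leq n$.
\item[(ii)] $\pP(\err_n(0)>1)\leq n^{-K}$.
\item[(iii)] If $s+t=n$ and $s,t\geq n/3$, then
$$|m_n-m_s-m_t|\leq Cg(n)^2\sqrt n,\qquad
\|n\Lambda_n-s\Lambda_s-t\Lambda_t\|\leq Cg(n)^2n.$$
\end{enumerate}
\end{proposition}

The proof is completed in Section~\ref{Sind}. It uses the following
comparison. Let $k$ be large. By \eqref{azuma}, with probability at least
$1-e^{-k}$ we have $\|\omega_z-\omega_z^{k^6}\|_1\leq k^{-5}$ for all
$|z-x|\leq2k$. On this event the two quenched laws up to time $k$ differ by at
most $k^{-4}$ in total variation. The annealed laws then differ by
$O(k^{-4})$. Hence, for all $t\leq k$,
\begin{equation}\label{compare}
\text{replacing $\omega$ by $\omega^{k^6}$ changes $m_t,\Lambda_t$ and, on
this event, $\err_t(x)$ by $O(k^{-2})$.}
\end{equation}

\subsection{Gaussian approximation}
From here to the end of Section~\ref{Sind}, we assume $\mathbf C(n-1)$ and let
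$v=m_n/n$ for the environment under consideration. In the next two lemmas the
constants depend only on $d$.

\begin{lemma}\label{velocity}
For $t\leq n$ we have $|m_t-tv|\leq C(\eta\sqrt t+t^{1/3})$.
\end{lemma}
\begin{proof}
Let $s,t\geq1$ and $u=s+t\leq n$. By the Markov property,
$$|m_u-m_s-m_t|\leq\pE\max_{|x|\leq u}|\Erw_xX_t-x-m_t|.$$
The right side is at most $2t$, and also at most
$C\eta\sqrt t+Ctu^dt^{-K}$. Using the first bound if $t\leq u^{1/3}$ and the
second otherwise, it is at most $B(u)=C(\eta\sqrt u+u^{1/3})$. Put
$b_t=m_t-tv$ and $M=\max_{t\leq n}|b_t|/B(t)$. For $t\leq n/2$,
$$|b_t|\leq\tfrac12\big(|b_{2t}|+B(2t)\big)\leq2^{-1/2}(M+1)B(t).$$
Since $b_n=0$, for $t>n/2$ we have $|b_t|\leq|b_{n-t}|+B(n)$. Thus
$M\leq2^{-1/2}(M+1)+\sqrt2$.
\end{proof}

\begin{lemma}\label{gauss}
Let $\eta$ be small and $t\leq n$ large. Suppose that $\dev_s(z)\leq3\eta$ for
all $t^{1/4}\leq s<t$ and $|z-x|\leq t$.
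\begin{enumerate}
\item[(i)] For $\lambda>0$,
$\Prw_x(\max_{s\leq t}|X_s-x-sv|>\lambda\sqrt t)\leq Ce^{-c\lambda}$.
\item[(ii)] There is a Gaussian law $\gamma_t$, not depending on $x$, with
mean $tv$ and covariance between $tI/(4d)$ and $tI$, such that for Lipschitz
$f:\R^d\to\R$,
$$\Big|P^tf(x)-\int f(x+y)\gamma_t(dy)\Big|\leq C\eta^{1/4}\sqrt t\,\Lip f.$$
\item[(iii)] There are $C_1,q_0>0$ such that for every $|b|\leq3\sqrt t$, with
$\Prw_x$-probability at least $q_0$, the walk stays within distance
$C_1\sqrt t$ of the segment $[x,x+tv]$ up to time $t$, and
$|X_t-x-tv-b|\leq\sqrt t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sqrt t\leq u\leq t$. The hypothesis and Lemma~\ref{velocity} give
$\Erw_z|X_s-z-sv|\leq C\sqrt u$ for all $s\leq u$ and all $z$ within reach.
(This is trivial for $s<t^{1/4}$, and $s=t$ needs one more step.) Ottaviani's
inequality, which uses only the strong Markov property, shows that
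$\max_{s\leq u}|X_s-z-sv|$ exceeds $C\sqrt u$ with probability at most $1/2$.
Iterating gives exponential tails on the scale $\sqrt u$, and in particular
(i).

For (ii), fix $k\geq2$, let $u=\lfloor t/k\rfloor$, and let $Q$ be the
transition operator of a Gaussian step with mean $m_u$ and covariance
$u\Lambda_u$. Let $\Lip f\leq1$, and let $f_\sigma$ be a mollification of $f$
on the scale $\sigma=k^{-1/6}\sqrt t$. Suppose $\dev_u\leq\eta'$ within
distance $t$ of $x$. A Taylor expansion at $z+m_u$ gives
$$|(P^u-Q)Q^if_\sigma(z)|\leq C\big(\eta'\sqrt u+\eta'u/\sigma+u^{3/2}/\sigma^2\big).$$
Telescoping over the $k$ blocks, and using $|f-f_\sigma|\leq C\sigma$, we get
\begin{equation}\label{lindeberg}
|P^tf(x)-Q^kf(x)|\leq C\big(k^{-1/6}+\eta'\sqrt k\big)\sqrt t+k.
\end{equation}
Take $\eta'=3\eta$ and $k=\lceil\eta^{-3/2}\rceil$, and move the mean from
$km_u$ to $tv$ by Lemma~\ref{velocity}.

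For (iii), apply (ii) to $f(y)=(1-|y-x-tv-b|/\sqrt t)_+$, whose Gaussian
integral is bounded below, and then (i) with a large $\lambda=C_1$.
\end{proof}

\section{Control on traps}\label{Strap}
It is important that $\zeta$ in the next lemma does not depend on $K$.

\begin{lemma}\label{trap}
There is $\zeta\in(0,1/100)$ such that for every $K\geq1000d$ and all large
$n$, Condition $\mathbf C(n-1)$ implies for every admissible environment
$$\pP\big(\Prw_{0,\omega}(\tau_{n^\zeta}\leq n^{1/20})<n^{-1/20}\big)\leq n^{-2K}.$$
\end{lemma}
\begin{proof}
The constants $C,c$ in this proof depend neither on $K$ nor on $\zeta$ or the
number $A$ below.

\emph{Step 1: crossings.} Let $s$ be a large integer with $s^2\leq n$. We call
the events in Lemma~\ref{gauss}(iii) with $t=s^2$ the \emph{crossings} from
$x$, and the set to which they confine the walk the \emph{tube} of $x$. Let
$Y$ be the maximum of $s\|\omega_z-\omega^s_z\|_1$ over the tube. Stop the
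walk at time $s^2$ or when it leaves the tube. By ellipticity, its laws in
$\omega$ and in $\omega^s$ have relative entropy at most $CY^2$, in either
order. So a crossing of probability at least $q$ in one environment has
probability at least $\exp(-(1+CY^2)/q)$ in the other. Let $q_1$ be this
number for $Y=1$ and $q=q_0$.

Call $x$ \emph{$s$-open} if all crossings from $x$ have probability at least
$q_1$ in $\omega^s$. This event depends only on the $\xi_y$ within distance
$s$ of the tube. By Lemma~\ref{gauss}, \eqref{azuma} and \eqref{greg}, it
fails with probability at most
$$Cs^{2d+2-K/2}+Cs^{d+1}e^{-c/g(s)^2}\leq s^{-K/3}.$$
If $x$ is $s$-open, its crossings have probability at least $e^{-C(1+Y^2)}$ in
$\omega$.

\emph{Step 2: rays.} Let $j_0$ and $J$ be minimal with
$2^{j_0}\geq(\log n)^{1/4}$ and $2^J\geq n^\zeta$. For a large constant $A$,
put $N_j=\lceil A\sqrt{(\log n)/j}\,\rceil\geq A$ for $j_0\leq j\leq J$. Let
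$s_1\leq\dots\leq s_M$ list each $2^j$, $j_0\leq j\leq J$, exactly $N_j$
times. We say that step $i$ has level $j$ if $s_i=2^j$. Put
$$D_i=2^{j_0}N_{j_0}+s_1+\dots+s_i,\qquad T_i=s_1^2+\dots+s_i^2.$$
Then $M\leq CA\sqrt\zeta\log n$, and $N_j/2\leq D_{i-1}/s_i\leq CN_j$ on level
$j$. Let $u$ be a unit vector with $v=|v|u$. For $\vartheta$ uniform in the
unit ball of $u^\perp$, consider the points
$$z_i(\vartheta)=T_iv+D_i(u+\vartheta),\qquad0\leq i\leq M.$$
From any site within $s_i$ of $z_{i-1}(\vartheta)$, a crossing on scale $s_i$
leads to within $s_i$ of $z_i(\vartheta)$.

For each step $i$, partition $u^\perp$ into cubes of side $s_i$. A \emph{cell}
is a pair $\alpha=(i,Q)$, where $Q$ is such a cube meeting the ball of radius
$D_{i-1}$. We write $j$ for its level. Let $\pi_\alpha$ be the probability
that $D_{i-1}\vartheta\in Q$. Then $\sum_Q\pi_{(i,Q)}=1$ and, because
$d\geq3$,
\begin{equation}\label{pialpha}
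\pi_\alpha\leq CN_j^{1-d}\leq\frac{Cj}{A^2\log n}.
\end{equation}
The starting sites of $\alpha$ are those within $s_i$ of
$T_{i-1}v+D_{i-1}u+Q$. Let $U_\alpha$ be the union of their tubes, $Y_\alpha$
the largest of their values of $Y$, and $\chi_\alpha$ the indicator that one
of them is not $s_i$-open. By Step 1, $\pE\chi_\alpha\leq2^{-jK/4}$.

\emph{Step 3: half of the rays are open.} Put $h_i=T_i|v|+D_i$, so that
$h_i-h_{i-1}\geq s_i$. The variables entering $\chi_\alpha$ have
$u$-coordinate in $[h_{i-1}-C_2s_i,h_i+C_2s_i]$, and their projections to
$u^\perp$ are within $C_2s_i$ of $Q$. If the intervals of two steps $i<i'$
meet, then $s_{i+1}+\dots+s_{i'-1}\leq2C_2s_{i'}$. Each level has at least $A$
steps, so for $A\geq4C_2+2$ this forces $i'-i\leq4C_2+1$. Hence each $\xi_y$
enters at most $C_3$ of the $\chi_\alpha$, with $C_3$ independent of $A$.
Level $j$ has at most $CN_j^d$ cells, and \eqref{finner} gives
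$$\pE\prod_\alpha2^{jK\chi_\alpha/(8C_3)}\leq
\exp\Big(\sum_{j=j_0}^JCN_j^d2^{-jK/8}\Big)\leq2 .$$
So $\sum_\alpha j\chi_\alpha\leq40C_3\log n$ except with probability
$2n^{-3K}$. By \eqref{pialpha} we can fix $A$ so large that this implies
$\sum_\alpha\pi_\alpha\chi_\alpha\leq1/2$.

\emph{Step 4: the cost of distant variables.} For $k\geq j$ put
$Z_{\alpha,k}=2^k\max_{z\in U_\alpha}\|\omega_z^{2^{k+1}}-\omega_z^{2^k}\|_1$.
By the Cauchy--Schwarz inequality and \eqref{azuma}, for some $c_1>0$,
$$Y_\alpha^2\leq C\sum_{k\geq j}2^{3(j-k)/2}Z_{\alpha,k}^2,\qquad
\pE\exp\big(c_1Z_{\alpha,k}^2/g(2^j)^2\big)\leq C|U_\alpha|\leq e^{Cj}.$$
Fix $\lambda>0$. We apply \eqref{finner} to these exponentials with exponents
$\lambda\pi_\alpha2^{3(j-k)/2}g(2^j)^2$. Given $y$, $j$ and $k$, there are at
most $C2^{k-j}$ steps $i$ of level $j$ for which $\xi_y$ enters some
$Z_{(i,Q),k}$. The exponents at $y$ therefore add up to at most
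$C\lambda\sum_{j\geq j_0}g(2^j)^2$, which is $o(1)$ by \eqref{test}. We obtain
$$\pE\exp\Big(c\lambda\sum_\alpha\pi_\alpha Y_\alpha^2\Big)\leq
\exp\Big(C\lambda\sum_{i\leq M}g(s_i)^2\log s_i\Big)=n^{o(1)}.$$
Taking $\lambda$ large, we see that
$\sum_\alpha\pi_\alpha Y_\alpha^2\leq\zeta\log n$ except with probability
$n^{-3K}$.

Outside the two exceptional events, Markov's inequality provides a
$\vartheta$ whose cells all have $\chi_\alpha=0$ and satisfy
$\sum Y_\alpha^2\leq3\zeta\log n$. The walk can get close to $z_0(\vartheta)$
along a fixed path of length $CD_0=o(\log n)$ and then perform the $M$
crossings. This takes at most $n^{3\zeta}$ steps, has probability at least
$n^{-CA\sqrt\zeta}$, and ends at distance at least $D_M-s_M>n^\zeta$. It
remains to choose $\zeta$ small.
\end{proof}

\section{Estimates in regular environments}\label{Sreg}
We now fix $\theta=\zeta/(10^5d)$ and $K=\lceil1000d/\theta\rceil$, let $n$ be
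large, and put
$$r=\lceil n^\theta\rceil,\qquad n_1=r^{1000},\qquad g_*=g(r).$$
By \eqref{greg}, $c/\log n\leq g_*\leq g(n)/\theta$ and $g_*^2\log n\to0$.

In this section and the next, we replace $\omega$ by $\omega^R$ with $R=n^6$.
We also let $\xi$ be periodic, with i.i.d.\ values on $\T=(\Z/10R\Z)^d$. Thus
$|\T|\leq n^{7d}$. Periodicity does not change the law of the environment in
a ball of radius $3n$. Such a ball feels at most one periodic copy of each
variable, and we identify $y\in\T$ with that copy.

A configuration is \emph{tame} if $\w_y\leq\log n$ for all $y$ and the average
of $\w_y^2$ over each lattice ball of radius $r$ is at most $4$. This fails
with probability at most $e^{-c\log^2n}$. A configuration is \emph{regular} if
it is tame and, for all $x$,
$$\dev_t(x)\leq3\eta\quad(\sqrt r\leq t<n),\qquad
\mix_t(x)\leq2\sqrt\delta\quad(\sqrt r\leq t\leq n_1).$$
By $\mathbf C(n-1)$ and the choice of $K$,
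\begin{equation}\label{pirreg}
\pP(\xi\text{ is not regular})\leq n^{-400d}.
\end{equation}
For the rest of this section $\xi$ is regular. Then Lemma~\ref{gauss} applies
for all $x$ and $r^2\leq t\leq n$.

\subsection{Heat kernel bounds}
The next two proofs fix $\delta$ and $\eta$ in terms of $d$ alone. Let
$\phi_\ell(z)=(1+|z|/\ell)^{-d-3}$. Since
$\phi_\ell(z+z')\leq\phi_\ell(z)/\phi_\ell(z')$, Lemma~\ref{gauss}(i) gives,
for $\ell\geq r$ and $t\leq n\wedge N^2\ell^2$,
\begin{equation}\label{peetre}
\big(\Erw_x\phi_\ell(X_t-y)^4\big)^{1/4}\leq C_N\,\phi_\ell(x+tv-y).
\end{equation}

\begin{lemma}\label{heat}
For $\ell\geq r$, $t\leq n$, $y\in\R^d$ and $\ell'=\ell\vee\sqrt t$,
$$\Erw_x\phi_\ell(X_t-y)\leq C(\ell/\ell')^{d-a}\phi_{\ell'}(x+tv-y).$$
\end{lemma}
\begin{proof}
We may take $\ell$ to be an integer. First let $t=N^2\ell^2$ for an integer
$N$, and $z=x+tv-y$. We claim that, if $\eta$ is small in terms of $N$,
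$$\Erw_x\phi_\ell(X_t-y)\leq CN^{-d}\phi_{N\ell}(z)$$
with $C$ independent of $N$. By Lemma~\ref{gauss}(i), the left side is at most
$\phi_\ell(z/2)+Ce^{-c|z|/(N\ell)}$. This suffices if
$|z|/(N\ell)$ exceeds a large constant depending on $N$. For smaller $z$ we
use Lemma~\ref{gauss}(ii). The Gaussian integral obeys the claimed bound
because $\phi_\ell*\phi_{N\ell}\leq C\ell^d\phi_{N\ell}$, and the error
$C\eta^{1/4}N$ does so for small $\eta$.

Fix $N$ with $C\leq N^a$. For general $t$, apply the claim with
$\ell,N\ell,N^2\ell,\dots$ as long as the times add up to at most $t$, and use
\eqref{peetre} for the time that is left.
\end{proof}

We have $(r+|z|)^{-\beta}\leq C\sum_{i\geq0}(2^ir)^{-\beta}\phi_{2^ir}(z)$ for
$\beta\in\{2,5/2\}$, and $d-a>5/2$. So for $s\leq n$,
\begin{equation}\label{riesz}
\Erw_x(r+|X_s-y|)^{-2}\leq\frac C{1+s},\qquad
\Erw_x\br{X_s-y}^{-5/2}\leq\frac{Cr^3}{(1+s)^{5/4}}.
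\end{equation}
Now $\kappa\leq C\br\cdot^{-5/2}$, and $|X_s-y|\geq|x-y|/2$ for
$s\leq|x-y|/2$. Therefore
\begin{equation}\label{kato}
\sum_{s\leq n}\Erw_x\kappa(X_s-y)\leq Cr^3\br{x-y}^{-1/4}.
\end{equation}

\subsection{Difference estimates}
Let $\Delta(\ell,t)$ be the supremum of $\|p_t(x,\cdot)-p_t(x',\cdot)\|_1$
over $x\equiv x'$ with $|x-x'|\leq\ell$. It is non-increasing in $t$, and
$\Delta(\ell',t)\leq C(1+\ell'/\ell)\Delta(\ell,t)$ for $\ell\geq2$.

\begin{lemma}\label{holder}
\begin{enumerate}
\item[(i)] For $4r^2\leq t\leq n$,
$\Delta(2\delta\sqrt t,t)\leq C\delta\leq\sqrt\delta/4$, with $C=C(d)$.
\item[(ii)] For $\ell\geq r$ and $1\leq t\leq n$,
$\Delta(\ell,t)\leq C(\ell/\sqrt t)^{1-a}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We take $1/\delta$ to be a large integer and $\eta\leq\delta^4$.

(i) Let $s=\lfloor t/3\rfloor$ and $\ell=\delta\sqrt s$. By regularity or by
induction on $t$, $\Delta(\ell,s)\leq2\sqrt\delta$. Let $|f|\leq1$ and
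$h=P^sf$. On a fixed parity class,
$|h(z)-h(z')|\leq C\sqrt\delta(1+|z-z'|/\ell)$. So on this class $h$ is within
$C\sqrt\delta$ of the Lipschitz function
$$h_1(y)=1\wedge\inf_z\big(h(z)+C\sqrt\delta\,|y-z|/\ell\big),$$
where $z$ runs over the class. Let $h_2=\int h_1(\cdot+y)\gamma_s(dy)$, so
that $\Lip h_2\leq C/\sqrt s$. By Lemma~\ref{gauss}(ii),
$|P^sh-h_2|\leq C\sqrt\delta$ on the parity class that leads to the fixed one
in $s$ steps. Now let $x\equiv x'$ and $|x-x'|\leq2\delta\sqrt t$, and choose
the class accordingly. Using Lemma~\ref{gauss}(ii) again,
$$|P^{3s}f(x)-P^{3s}f(x')|\leq C\sqrt\delta\,\Delta(2\delta\sqrt t,s)
+|P^sh_2(x)-P^sh_2(x')|\leq C\delta.$$

(ii) We may take $\ell$ to be an integer. Let $s=(\ell/\delta)^2$. By (i), two
walks started within distance $\ell$, with equal parity, can be coupled so
that $X_s\neq X_s'$ has probability at most $C\delta$. By
Lemma~\ref{gauss}(i), the expectation of $1+|X_s-X_s'|/\sqrt s$ on this event
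is at most $C\delta\log(1/\delta)$. Hence
$$\Delta(\ell,s+u)\leq C\delta\log(1/\delta)\Delta(\ell/\delta,u)
\leq\delta^{1-a}\Delta(\ell/\delta,u).$$
Iterate this as long as the times add up to at most $t$, and finish with
$\Delta\leq2$.
\end{proof}

Combine (ii) for $\ell=r$ with Lemma~\ref{gauss}(i), cutting off at distance
$(\sqrt s\vee r)\log^2n$. This gives, for $s\leq t$ and $r^2\leq t\leq n$,
\begin{equation}\label{lip}
|\nabla P^sf|\leq r^2t^a\Lip f.
\end{equation}
To apply this to $f\in\cT_{t,x}$, let $\tilde f$ be $f$ composed with the
nearest point projection onto the ball of radius $\sqrt t\log^2n$ around
$x+m_t$. Then
\begin{equation}\label{trunc}
|\tilde f|\leq|f|\wedge\log^4n,\qquad\Lip\tilde f\leq Ct^{-1/2}\log^2n,\qquad
|P^t(f-\tilde f)(x)|\leq e^{-c\log^2n}.
\end{equation}
The last bound uses only the tail estimate of Lemma~\ref{gauss}(i).

\subsection{Changing a few variables}
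\begin{lemma}\label{stable}
Let $\omega'$ come from a tame configuration that agrees with $\xi$ outside
$S\subset\T$. Let $\rho=(r^4|S|)^5\leq n$ and $n_1\leq t\leq n$, and suppose
that
\begin{equation}\label{exit}
\Prw_{x,\omega'}(\tau_\rho\leq t^{1/20})\geq t^{-1/20}\quad\text{for all }x.
\end{equation}
Then $|P'^tf(x)-P^tf(x)|\leq t^{-1/5}$ for all $x$ and $f\in\cT_{t,x}$, and
$\omega'$ has $\mix_t\leq\sqrt\delta/2$ everywhere.

If $|S|=1$, then \eqref{exit} holds as soon as $\omega'$ has
$\dev_s\leq3\eta$ everywhere for $\sqrt r\leq s\leq n_1$.
\end{lemma}
\begin{proof}
Put $h(z)=\|\omega_z'-\omega_z\|_1\leq2\log n\sum_{y\in S}\kappa(z-y)$ and
$\Gamma=\sup_x\Erw'_x\sum_{s<n}h(X_s)$. Call a site \emph{far} if it has
distance at least $(r^4|S|)^4$ from $S$. By \eqref{kato},
$\Erw_x\sum_{s<n}h(X_s)\leq1/2$ for far $x$. Couple the two walks so that they
separate at $z$ with probability $h(z)/2$. This shows that
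$\Erw'_x\sum_{s<n}h(X_s)\leq1/2+\Gamma/4$ for far $x$.

A path that travels distance $\rho>|S|(2(r^4|S|)^4+2)$ contains a far site. By
\eqref{exit}, the mean time to reach a far site in $\omega'$ is at most
$t^{1/10}$. Hence $\Gamma\leq2t^{1/10}+1/2+\Gamma/4$, so
$\Gamma\leq Ct^{1/10}$.

We now use Duhamel's formula
\begin{equation}\label{duhamel}
P'^u-P^u=\sum_{s<u}P'^s(P'-P)P^{u-s-1}.
\end{equation}
With \eqref{lip} it gives
$|P'^uf-P^uf|\leq\Gamma r^2t^a\Lip f\leq t^{1/4}\Lip f$ for $u\leq t$. In
particular, $\Erw'_x|X_u-x-uv|\leq C\sqrt t$ for all $x$ and $u\leq t$. As in
the proof of Lemma~\ref{gauss}(i), the tail estimate at time $t$ follows for
$\omega'$. So \eqref{trunc} holds in both environments, and the first claim
follows.

By \eqref{duhamel} and Lemma~\ref{holder}(ii), the average of
$\|p'_u(x,\cdot)-p_u(x,\cdot)\|_1$ over $t/2<u\leq t$ is at most
$C\Gamma r\,t^{-(1-a)/2}=o(1)$. As $\|p_u'(x,\cdot)-p_u'(x',\cdot)\|_1$ is
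non-increasing in $u$, the second claim follows from Lemma~\ref{holder}(i).
For the last claim, apply Lemma~\ref{gauss}(iii) to $\omega'$ at time
$r^{40}$, with $|b|=3r^{20}$ and $b\cdot v\geq0$.
\end{proof}

\subsection{Sensitivity to a single variable}
For $u\leq t$ define
$$\cD^u_{x,t}f(y)=\w_y\sum_{s<u}\Erw_x\big[\kappa(X_s-y)\,|\nabla P^{t-s-1}f|(X_s)\big],
\qquad\|f\|_{x,t}=\big(\Erw_xf(X_t)^4\big)^{1/4},$$
and $\cD_{x,t}=\cD^t_{x,t}$. The norm $\|\cdot\|_{\ell^2}$ is taken in the
variable $y$.

\begin{lemma}\label{response}
For $r^{40}\leq u\leq t\leq n$ we have
$\|\cD^u_{x,t}f\|_{\ell^2}\leq Cg_*(u/t)^{1/4}\|f\|_{x,t}$.
\end{lemma}
\begin{proof}
Let $\mathcal K(z,z')=\sum_y\w_y^2\kappa(z-y)\kappa(z'-y)$. By tameness, the
$y$ at distance more than $2r$ from $z$ and $z'$ contribute at most
$C\kappa*\kappa(z-z')$. The others contribute at most $C\log^2n$ in any case,
and at most $Cr^{d/2-1}|z-z'|^{-1-d/2}\log^2n$ if $|z-z'|\geq4r$. With
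\eqref{conv},
$$\mathcal K(z,z')\leq Cg_*^2(r+|z-z'|)^{-2}+Cr^3\br{z-z'}^{-5/2}.$$
For a time interval $I$ put
$\mathcal K_I=\sup_z\sum_{s\in I}\Erw_x\mathcal K(z,X_s)$. By \eqref{riesz},
$\mathcal K_I\leq Cr^6$ always, and $\mathcal K_I\leq Cg_*^2$ if
$I\subset[b/2,b)$ with $b\geq r^{25}$.

Write $A_s=|\nabla P^{t-s-1}f|(X_s)$, and let $\hat X,\hat A$ belong to an
independent walk in the same environment. The part of $\cD^u_{x,t}f$ with
$s\in I$ has squared norm
$$\sum_{s,s'\in I}\Erw_x\big[\mathcal K(X_s,\hat X_{s'})A_s\hat A_{s'}\big]
\leq\mathcal K_I\sum_{s\in I}\Erw_xA_s^2 .$$
The process $P^{t-s}f(X_s)$ is a martingale. By ellipticity, for
$r^2\leq b\leq t$,
$$\sum_{s<b}\Erw_xA_s^2\leq C\Erw_x\big|P^{t-b}f(X_b)-P^{t-b}f(\hat X_b)\big|^2
\leq C(b/t)^{1/2}\|f\|_{x,t}^2 .$$
The second inequality is trivial for $b>t/2$. Otherwise, H\"older's inequality
bounds the middle term by
$C\big(\Erw_x\Delta(|X_b-\hat X_b|,t-b)^3\big)^{1/2}\|f\|^2_{x,t}$, and
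Lemmas~\ref{holder}(ii) and~\ref{gauss}(i) apply.

Split $[0,u)$ into an initial interval of length about $r^{25}$ and dyadic
blocks. The blocks contribute a geometric series of the required size. The
initial interval contributes at most $Cr^3(r^{25}/t)^{1/4}\|f\|_{x,t}$, which
is smaller because $u\geq r^{40}$.
\end{proof}

\begin{lemma}\label{linear}
Let $n_1\leq t\leq n$. There is a function $\mathcal R_{x,t}$, determined by
$\xi$, with $\|\mathcal R_{x,t}\|_{\ell^2}\leq t^{2/5}$ and the following
property. If $\xi^y$ is regular and $\omega'=\omega(\xi^y)$, then
$$\Big|P'^tf(x)-P^tf(x)-\sum_{s<t}P^s(P'-P)P^{t-s-1}f(x)\Big|
\leq\mathcal R_{x,t}(y)\Lip f.$$
The sum over $s$ is at most $2\w(\xi_y')\cD_{x,t}f(y)$ in modulus.
\end{lemma}
\begin{proof}
The last sentence is immediate from $\mathbf D(g)$. By \eqref{duhamel} with
the two environments exchanged, the remainder is
$\sum_{s<t}P^s(P'-P)(P'^{t-s-1}-P^{t-s-1})f(x)$. By \eqref{duhamel},
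\eqref{lip}, and \eqref{kato} for $\omega'$,
$$|(P'^u-P^u)f(z)|\leq Cr^5t^a\log n\,\br{z-y}^{-1/4}\Lip f\qquad(u\leq t).$$
With $k=\br\cdot^{-5/4-d/2}$ we may thus take
$\mathcal R_{x,t}(y)=Cr^5t^a\log^2n\sum_{s<t}\Erw_xk(X_s-y)$. Since
$k*k\leq C\br\cdot^{-5/2}$, \eqref{riesz} gives
$\|\Erw_xk(X_s-\cdot)\|_{\ell^2}^2\leq Cr^3(1+s)^{-5/4}$. Hence
$\|\mathcal R_{x,t}\|_{\ell^2}\leq r^7t^{3/8+a}\leq t^{2/5}$.
\end{proof}

\section{Proof of the main technical statement}\label{Sind}
We stay in the periodic, finite range setting. Each part of
Proposition~\ref{main} is proved with room to spare, and then passes to the
original environment by \eqref{compare} with $k=n$.

\subsection{Concentration: proof of (i)}
Let $(F_i)$ be the family of all variables $P^tf(x)-\pE P^tf(x)$ with
$n_1\leq t\leq n$, $x\in\T$ and $f\in\cT_{t,x}$. There are at most $n^{8d}$ of
them, and $|F_i|\leq8n$. By Lemmas~\ref{stable}--\ref{linear} and
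\eqref{trunc}, whenever $\xi$ and $\xi^y$ are regular,
\begin{equation}\label{biy}
|F_i(\xi)-F_i(\xi^y)|\leq\w(\xi_y')b_{i,y}(\xi),\qquad
\sum_yb_{i,y}^2\leq Cg_*^2,\qquad b_{i,y}\leq n_1^{-1/5}.
\end{equation}
Apply Lemma~\ref{conc} with $q=3K\log n$ and with $B$ the set of
configurations that are not regular. Since $g_*^2\log n\to0$, we have
$\|Z\|_{L^q}=o(1)$, and $\pP(Z>e\|Z\|_{L^q})\leq n^{-3K}$. By \eqref{pirreg}
and Markov's inequality for $\cH1_B$, there is a sequence $\alpha_n'\to0$ with
\begin{equation}\label{first}
\pP\big(\max_iF_i>\alpha_n'\big)\leq n^{-3}.
\end{equation}
As $n_1\leq n^{1/5}$, this proves (i).

\subsection{Recovering the probability: proof of (ii)}
The bound \eqref{first} is far weaker than $n^{-K}$. We improve it in three
steps.

\emph{Step 1: only small scales matter.} Let $B$ now be the event that $\xi$
is not tame, or that $\err_t(x)>2$ for some $x$ and some
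$\sqrt r\leq t\leq n_1$. With $\lambda=\log^2n$, put
$$\Xi=\lambda^{-1}\log\sum_ie^{\lambda F_i},\qquad F=\Xi\wedge\eta.$$
Then $0\leq\max_iF_i\leq\Xi\leq\max_iF_i+o(1)$, so $\pE F=o(1)$ by
\eqref{first}.

Suppose that $\xi,\xi^y\notin B$ and $F(\xi)\neq F(\xi^y)$. One of the two
configurations has $\Xi<\eta$ and is therefore regular. By Lemma~\ref{stable},
each $F_i$ differs by at most $n_1^{-1/5}\leq1/\lambda$ between them. So both
are regular. With the probability weights $\pi_i\propto e^{\lambda F_i(\xi)}$,
$$|F(\xi)-F(\xi^y)|\leq\lambda^{-1}\Big|\log\sum_i\pi_ie^{\lambda(F_i(\xi^y)-F_i(\xi))}\Big|
\leq2\w(\xi_y')\sum_i\pi_ib_{i,y}(\xi).$$
Thus Lemma~\ref{conc} applies to $F$ and $B$, with $b_y=2\sum_i\pi_ib_{i,y}$
for regular $\xi$ and $b_y=0$ otherwise. Outside an event $\mathcal N_1$ of
probability at most $n^{-3K}$, we get $F\leq o(1)+2\eta\cH1_B$.

Call $\xi$ \emph{good} if $\xi\notin B$ and $\max_iF_i\leq\eta/4$. Good
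configurations are regular, and we have shown that
\begin{equation}\label{notgood}
\{\xi\text{ is not good}\}\subset\mathcal N_1\cup B\cup\{\cH1_B>1/10\}.
\end{equation}

\emph{Step 2: localization.} Let $B_x$ be the event that the admissible
environment $\omega^{n_1^6}$ has $\err_t(x)>1$ for some
$\sqrt r\leq t\leq n_1$. It depends on the variables within distance $2n_1^6$
of $x$, and $\pP(B_x)\leq n^{-400d}$ by $\mathbf C(n-1)$. By \eqref{compare},
$B\subset\mathcal N_0\cup\bigcup_{x\in\T}B_x$ with
$\pP(\mathcal N_0)\leq e^{-c\log^2n}$. Put
$$B_x'=B_x\cup\{\cH1_{B_x}>1/(20|\T|)\},\qquad
\mathcal N=\mathcal N_0\cup\mathcal N_1\cup\{\cH1_{\mathcal N_0}>1/20\}.$$
By \eqref{notgood}, every configuration outside
$\mathcal N\cup\bigcup_xB_x'$ is good. By the properties of $\cH$, the event
$B_x'$ depends on the same variables as $B_x$, and
$$\sum_{x\in\T}\pP(B_x')\leq1/2,\qquad\pP(\mathcal N)\leq2n^{-3K}.$$

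\emph{Step 3: resampling.} Following~\cite{MT}, as long as some $B_x'$ occurs,
take the first such $x$ and resample all variables within distance $2n_1^6$ of
it. To analyze this, fix $x_1,\dots,x_k$ and perform the corresponding
resamplings unconditionally. The event that $B'_{x_i}$ holds just before the
$i$th resampling depends only on values discarded at that moment. These $k$
events and the final configuration are therefore independent, and the final
configuration has law $\pP$.

Summing over the sequences $x_1,\dots,x_k$, we see that the procedure lasts
$r$ rounds or more with probability at most $2^{-r}$, and ends in $\mathcal N$
with probability at most $2\pP(\mathcal N)$. Otherwise the original
configuration agrees with a good one outside a set $S$ with
$|S|\leq n_1^{7d}$. By the choice of $\theta$, $(r^4|S|)^5\leq n^\zeta$.

By Lemma~\ref{trap}, the original configuration is tame and satisfies
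\eqref{exit} for $t=n$, except with probability $2|\T|n^{-2K}$. Apply
Lemma~\ref{stable} with the good configuration in the role of $\xi$. It shows
that the original one has $\err_n(0)\leq1/2$. All exceptional probabilities
add up to less than $n^{-K}/2$, and (ii) follows.

\subsection{The annealed covariance: proof of (iii)}
Let $f\in\cT_{n,0}$ and $L=\sqrt n$, and put
$$H=P^t\tilde f-\pE P^t\tilde f,\qquad\nu=p_s(0,\cdot)-\bar p_s,\qquad
W(z)=1+|z-sv|^2/n.$$
By the Markov property, \eqref{trunc} and \eqref{pirreg},
\begin{equation}\label{defect}
\bar p_n(f)-(\bar p_s*\bar p_t)(f)=\pE\,\nu(H)+O(1/n).
\end{equation}
We show that the right side is $O(g_*^2)$, by obtaining one factor $g_*$ from
$H$ and one from $\nu$.

Let $\ell$ run over the powers of two in $[L\log^{-12}n,L]$. Fix a site $z_0$
of the parity of $s$. For $z\in z_0+\ell\Z^d$, let
$\psi_{\ell,z}(y)=\prod_i(1-|y_i-z_i|/\ell)_+$. We claim that for
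$|z-sv|\leq2L\log^2n$, and for $z'\equiv z$ with $|z'-z|\leq C\ell$,
\begin{align}
\|H(z)\|_{L^2}&\leq Cg_*W(z),\label{Ha}\\
\|H(z)-H(z')\|_{L^2}&\leq Cg_*(\ell/L)^{1/4}W(z),\label{Hb}\\
\|\nu(\psi_{\ell,z})\|_{L^2}&\leq Cg_*(\ell/L)^{d-2a}\phi_L(z-sv)+n^{-1/11}.\label{Hc}
\end{align}
We use the Efron--Stein inequality
$\operatorname{Var}F\leq\sum_y\pE(F(\xi)-F(\xi^y))^2$ together with
Lemma~\ref{linear}. The remainders $\mathcal R$ and the configurations that
are not regular contribute at most $n^{-1/11}$ to each norm. In \eqref{Ha} and
\eqref{Hb} this is absorbed by the right side. It remains to bound the linear
terms in $\ell^2$, for regular $\xi$.

Since $\|\tilde f\|_{z,t}\leq CW(z)$, Lemma~\ref{response} gives \eqref{Ha}.

For \eqref{Hb}, split the linear term at time $u=\lfloor t\ell/(2L)\rfloor$.
Up to the factor $2\w(\xi_y')$, it is bounded by
$$\cD^u_{z,t}\tilde f+\cD^u_{z',t}\tilde f+
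\sum_x|p_u(z,x)-p_u(z',x)|\,\cD_{x,t-u}\tilde f.$$
By Lemma~\ref{response} and H\"older's inequality, this has norm at most
$Cg_*\big((u/t)^{1/4}+\Delta(C\ell,u)^{3/4}\big)W(z)$. Now apply
Lemma~\ref{holder}(ii).

For \eqref{Hc}, let $J\geq1$ be minimal with $s2^{1-J}\leq\ell^2$. Put $u_0=0$,
$u_i=\lceil s2^{i-J}\rceil$ for $1\leq i\leq J$, and
$\ell_i=\ell\vee\sqrt{u_i}$. Then
$$\cD_{0,s}\psi_{\ell,z}=\sum_{i<J}\sum_xp_{s-u_{i+1}}(0,x)\,
\cD_{x,u_{i+1}-u_i}\big(P^{u_i}\psi_{\ell,z}\big).$$
Here $u_{i+1}-u_i$ is of order $\ell_i^2$. By Lemma~\ref{response},
Lemma~\ref{heat} and \eqref{peetre}, the last factor has norm at most
$Cg_*(\ell/\ell_i)^{d-a}\phi_{\ell_i}(x+u_{i+1}v-z)$. Since
$\ell_i\vee\sqrt{s-u_{i+1}}$ is of order $L$, Lemma~\ref{heat} bounds the sum
over $x$ by $Cg_*(\ell/L)^{d-a}\phi_L(z-sv)$. Finally
$J\leq C(L/\ell)^a$, and \eqref{Hc} follows.

Now let $H_\ell=\sum_zH(z)\psi_{\ell,z}$ be the multilinear interpolation of
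$H$ on $z_0+\ell\Z^d$. The interpolation spaces are nested, so
$$\nu(H_\ell-H_{2\ell})=\sum_{z\in z_0+\ell\Z^d}\big(H(z)-H_{2\ell}(z)\big)\nu(\psi_{\ell,z}).$$
The points with $|z-sv|>2L\log^2n$ contribute $O(1/n)$ in mean, by
Lemma~\ref{gauss}(i) and \eqref{pirreg}. The number of other points is at most
a power of $\log n$. Hence \eqref{Hb} and \eqref{Hc} give
$$\pE|\nu(H_\ell-H_{2\ell})|\leq Cg_*^2(\ell/L)^{1/4-2a}+n^{-1/12}.$$
In the same way, \eqref{Ha} and \eqref{Hc} give $\pE|\nu(H_\ell)|\leq Cg_*^2$
for the largest $\ell$. For the smallest $\ell$, Lemma~\ref{holder}(ii) and
\eqref{pirreg} give
$$\pE|\nu(H-H_\ell)|\leq C(\ell/L)^{1/2}\log^4n\leq Cg_*^2.$$
Summing over $\ell$ shows that \eqref{defect} is $O(g_*^2)=O(g(n)^2)$. For
linear $f$ this is the first bound in (iii). For quadratic $f$ it bounds
$n\Lambda_n-s\Lambda_s-t\Lambda_t-(m_s+m_t-m_n)^{\otimes2}$ by $Cg(n)^2n$,
which gives the second. Proposition~\ref{main} is proved.\qed

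\section{The quenched invariance principle}\label{Sclt}
\subsection{Condition C holds at all times}
Enlarge $n_0$ so that $C\sum_{k\geq0}g((3/2)^kn_0)^2\leq1/(4d)$, with $C$ from
Proposition~\ref{main}(iii). This is possible by \eqref{test}.

For simple random walk, $\dev_t=0$, $\Lambda_t=I/d$ and $\mix_t\leq C(d)\delta$
for all $t$. We may assume that $\delta$ was chosen with
$C(d)\delta\leq\sqrt\delta/2$. So if $\e=\e_0$ is small enough, every
admissible environment has $\err_t\leq1$ surely and
$\|\Lambda_t-I/d\|\leq1/(4d)$, for all $t\leq n_0$.

Assume $\mathbf C(n-1)$ for some $n>n_0$. Proposition~\ref{main}(ii) gives the
first requirement of $\mathbf C(n)$. By (iii), $\|\Lambda_n-I/d\|$ exceeds the
larger of the same norms at $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ by at
most $Cg(n)^2$. Repeating this until the time is at most $n_0$ gives the
second requirement. Thus $\mathbf C(n)$ holds for all $n$.

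\subsection{Velocity and diffusion matrix}
By Proposition~\ref{main}(iii) with $s=t$ and by \eqref{test}, the limits
$$v(n)=\lim_{k\to\infty}m_{2^kn}/(2^kn),\qquad
\Sigma(n)=\lim_{k\to\infty}\Lambda_{2^kn}$$
exist, and $m_n-nv(n)=o(\sqrt n)$ and $\Lambda_n-\Sigma(n)=o(1)$. Apply (iii)
to $2^k\lfloor n/2\rfloor$ and $2^k\lceil n/2\rceil$, and let $k\to\infty$.
For $n\geq2$, this expresses $(v(n),\Sigma(n))$ as a convex combination of its
values at $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. By induction it does
not depend on $n$. From now on we denote it by $(v,\Sigma)$, so that
\begin{equation}\label{limits}
m_n=nv+o(\sqrt n),\qquad\Lambda_n\to\Sigma\geq I/(2d).
\end{equation}
Under $\mathbf{A1}$, $m_n=0$ and $\Lambda_n$ is diagonal. Hence $v=0$ and
$\Sigma$ is diagonal.

\subsection{Proof of Theorem~\ref{thm-clt} and Corollary~\ref{cor-times}}
By the Borel--Cantelli lemma, for almost every $\omega$ the event in
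Proposition~\ref{main}(i) occurs for all large $n$. Fix such an $\omega$. By
scaling, it suffices to treat the time interval $[0,1]$.

Let $h\in(0,1]$, and let $t=t(n)\leq n$ satisfy $t/n\to h$. In
\eqref{lindeberg} we may take $\eta'=\alpha_n$. Let $n\to\infty$ and then
$k\to\infty$, and use \eqref{limits}. It follows that the law of
$(X_t-x-tv)/\sqrt n$ under $\Prw_{x,\omega}$ converges to the centered
Gaussian law with covariance $h\Sigma$, uniformly in $|x|\leq n$ and over
$1$-Lipschitz test functions. The Markov property then gives convergence of
the finite-dimensional distributions.

By Lemma~\ref{gauss}(i) and \eqref{limits}, for large $n$ the rescaled path
oscillates by more than $\lambda$ on one of the intervals
$[ih,(i+1)h]\cap[0,1]$ with probability at most
$Ch^{-1}e^{-c\lambda/\sqrt h}$. This tends to zero with $h$, which proves
tightness and the theorem.

If $v=0$, then $\tau_L/L^2$ converges in law to the exit time of the limiting
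Brownian motion from the unit ball, whose mean is
$1/\operatorname{tr}\Sigma$. By Lemma~\ref{gauss}(iii) with
$t=n=\lceil4L^2\rceil$, the walk leaves the ball of radius $L$ within $t$
steps with probability at least $q_0$, from every starting point in it. So
$\tau_L/L^2$ is uniformly integrable, and the corollary follows.\qed

\section{Optimality of the integral test}\label{Ssharp}
We prove Theorem~\ref{thm-sharp}. Here $g$ is positive and non-increasing, and
\eqref{test} fails.

\subsection{Construction of the environment}
Let $\xi_y=(\xi_{y,j})_{j\geq1}$ consist of independent fair signs. Let
$\chi\geq0$ be a nonzero smooth radial function supported in the unit ball.
Define
$$\psi_j(x)=2^{-jd}\sum_z\chi\Big(\frac{z-x}{2^j}\Big)
\sin\Big(2^{-jd/2}\sum_y\chi\Big(\frac{y-z}{2^j}\Big)\xi_{y,j}\Big).$$
These fields are independent, stationary and centered. They are bounded by
$C$, their first differences by $C2^{-j}$, and their second differences by
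$C4^{-j}$. Let $b^j$ be the flow that sends the amount $\psi_j(x)$ around each
square $x,\,x+e_2,\,x+e_2+e_3,\,x+e_3$. Explicitly,
$$b^j_{e_2}(x)=\psi_j(x)-\psi_j(x-e_3),\quad
b^j_{e_3}(x)=\psi_j(x-e_2)-\psi_j(x),\quad b^j_{-e}(x)=-b^j_e(x-e),$$
and $b^j_e=0$ in the other directions. Note that $\sum_eb_e^j=0$.

Let $\beta_j=b^j_{e_2}(0)-b^j_{-e_2}(0)$. We have
$\pE[\xi_{y,j}\sin(\sum_zh_z\xi_{z,j})]=\sin h_y\prod_{z\neq y}\cos h_z$. So
Bessel's inequality and Riemann sums give
$$\liminf_{j\to\infty}4^j\pE\beta_j^2\geq
\lim_{j\to\infty}4^j\sum_y(\pE\,\xi_{y,j}\beta_j)^2
=4e^{-\|\chi\|_{L^2}^2}\|\partial_3\chi*\chi\|_{L^2}^2>0.$$
From now on $j\geq j_0$, with $j_0$ such that $4^j\pE\beta_j^2\geq c$. For
small $\e'>0$ put
$$\omega_x(e)=\frac1{2d}+\sum_j\gamma_jb_e^j(x),\qquad\gamma_j=\e'g(2^{j+2}).$$
Then $\sum_j\gamma_j^2=\infty$.

Conditions $\mathbf B$ and, for small $\e'$, $\mathbf{A0}(\e\wedge1/(4d))$ are
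clear. The law of $(\psi_j)$ is invariant under translations, coordinate
reflections and a change of sign, which gives $\mathbf{A1}$. Changing $\xi_y$
changes $b^j_e(0)$ by at most $C2^{-j(1+d/2)}$, and not at all unless
$\br y\leq2^{j+2}$. Summing over $j$ gives $\mathbf D(g)$ with $\w\equiv1$,
for small $\e'$.

\subsection{Failure of tightness}
We regard a function of $\xi$ as a stationary field, write $T_e$ for the shift
and $D_e=T_e-1$, and put $\|Df\|^2=\sum_e\pE|D_ef|^2$. On such functions
$$P-1=\frac1{2d}\sum_eD_e+\mathcal A,\qquad
\mathcal A=\sum_i\gamma_i\mathcal A_i,\qquad\mathcal A_i=\sum_eb_e^i(0)D_e.$$
Each $\mathcal A_i$ is antisymmetric in $L^2(\pP)$. In particular,
$\pE Pf=\pE f$. The local drift in direction $e_2$ is
$\beta=\sum_j\gamma_j\beta_j$.

Suppose that $X_n/\sqrt n$ is tight under the annealed law. For
$\lambda\in(0,1)$ let $k=k_0\sqrt\lambda$ and
$$U(x)=\sum_{n\geq0}\frac\lambda{(1+\lambda)^{n+1}}
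\Erw_{x,\omega}e^{\mathrm ikX_n\cdot e_2},\qquad u_\lambda=U(0).$$
By tightness we can fix $k_0>0$ with $|\pE u_\lambda|\geq1/2$ for all
$\lambda$. We have $|U|\leq1$, $|PU-U|\leq2\lambda$ and
$U(e)=e^{\mathrm ike\cdot e_2}T_eu_\lambda$. Since $|U|^2$ is stationary,
$$\pE\sum_e\omega_0(e)|U(e)-U(0)|^2
=-2\operatorname{Re}\pE\big[\overline{U(0)}\,(PU-U)(0)\big]\leq4\lambda.$$
Hence $h_\lambda=u_\lambda/(\mathrm ik)$ satisfies $\|Dh_\lambda\|\leq C$.
Along a sequence $\lambda\to0$, $u_\lambda$ converges weakly in $L^2$. The
limit is shift invariant, so it is a constant $\mu$, and $|\mu|\geq1/2$.
Dividing $(PU-U)(0)$ by $\mathrm ik$, we find that
\begin{equation}\label{corrector}
(P-1)h_\lambda\to-\mu\beta\quad\text{weakly in }L^2(\pP).
\end{equation}

We test this against
$$f=\sum_{j\leq J}\frac{\gamma_j}{S_j}f_j,\qquad f_j=4^j\beta_j,\qquad
S_j=1+\sum_{i\leq j}\gamma_i^2.$$
Put $\Theta=\sum_{j\leq J}\gamma_j^2/S_j$. Since $\sum_j\gamma_j^2=\infty$, the
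Abel--Dini theorem gives $\Theta\to\infty$ as $J\to\infty$. We have
$|f_j|\leq C2^j$ and $|D_ef_j|\leq C$. By independence,
$$\pE[\beta f]\geq c\Theta,\qquad\|Df\|^2\leq C\Theta.$$

Next we write $\pE[h\mathcal A_if_j]=\sum_e\pE[D_eh\,G^e_{ij}]$, where
$G^e_{ij}$ is bilinear in $(\psi_i,\psi_j)$ and does not depend on $h$. For
$i>j$, antisymmetry lets us take $G^e_{ij}=-b_e^i(0)f_j$, so that
$|G^e_{ij}|\leq C2^{j-i}$. For $i\leq j$, let $x_0,\dots,x_3$ be the corners
$0,e_2,e_2+e_3,e_3$. By stationarity, $\pE[h\mathcal A_if_j]$ is the
expectation of
$$\psi_i(0)\Big[\big(h(x_2)-h(x_0)\big)\big(f_j(x_3)-f_j(x_1)\big)
-\big(h(x_3)-h(x_1)\big)\big(f_j(x_2)-f_j(x_0)\big)\Big],$$
which gives such a representation with $|G^e_{ij}|\leq C$.

As $\pE D_eh=0$, we may subtract from $G^e_{jj}$ its mean. The $\psi_j$ are
independent and centered, so $G^e_{ij}$ and $G^e_{i'j'}$ are then orthogonal
unless $\{i,j\}=\{i',j'\}$. Consequently
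$$|\pE[h\mathcal Af]|^2\leq C\|Dh\|^2\sum_{j\leq J}\frac{\gamma_j^2}{S_j^2}
\Big(\sum_{i\leq j}\gamma_i^2+\sum_{i>j}4^{j-i}\gamma_i^2\Big)\leq C\Theta\|Dh\|^2.$$
Together with the bound on $\|Df\|$, this gives
$|\pE[f(P-1)h_\lambda]|\leq C\sqrt\Theta$. By \eqref{corrector},
$c\Theta\leq C\sqrt\Theta$ for every $J$, a contradiction. So $X_n/\sqrt n$ is
not tight.

Finally, the conclusion of Theorem~\ref{thm-clt} would force $v=0$ by
$\mathbf{A1}$, and would then imply tightness.\qed

\end{document}
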